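\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\e}{\varepsilon}

\begin{document}
\title[Real rank zero and nuclear dimension]{Real rank zero $C^*$-algebras have nuclear dimension zero, one or infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a $C^*$-algebra with real rank zero and finite nuclear dimension has nuclear dimension at most one. Nothing is assumed about its ideals or its traces.
\end{abstract}
\maketitle

\section{Introduction}

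Covering dimension has more than one counterpart for $C^*$-algebras. Real rank zero, which asks that self-adjoint elements be approximable by ones of finite spectrum, is the usual substitute for total disconnectedness (\cite{BP}). Nuclear dimension is one less than the number of colours needed in finite-dimensional approximations of the identity map (\cite{WZ10}). A commutative algebra has real rank zero exactly when its nuclear dimension is zero, whereas the Cuntz algebras have real rank zero and nuclear dimension one. This paper determines how far apart the two notions can be.

A simple $C^*$-algebra has nuclear dimension $0$, $1$ or $\infty$ (\cite{Wi12,CETWW,CE}). Without simplicity every value occurs, because of the commutative examples. Schafhauser, Tikuisis and White ask whether the trichotomy persists when no quotient has a hereditary subalgebra $C_0(X)$ with $\dim X\geq2$ (\cite[Problem LXXXI]{STW}). Real rank zero passes to quotients and hereditary subalgebras, so all algebras of real rank zero satisfy this hypothesis.

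The answer is positive for separable $\mathcal O_\infty$-stable algebras (\cite{BGSW}) and, by a recent preprint, for all separable algebras with no elementary subquotient (\cite{OAI}). When matrix algebras or the compact operators do occur as subquotients, the published results concern particular constructions. Brake and Winter treated the Toeplitz algebra (\cite{BW}). Easo et al.\ treated unital extensions of Kirchberg algebras by stable AF algebras (\cite{Easo}), and further extensions are handled in \cite{Ev,ENSW,EFS}. Evington, Faurot and Schafhauser obtained the bound one for graph algebras with Condition (K) (\cite{EFS}), and Guo, Li, Zhang and Zhu obtained it for nuclear uniform Roe algebras (\cite{GLZZ}). We settle the problem for all algebras of real rank zero.

\begin{theorem}\label{main}
Let $A$ be a $C^*$-algebra of real rank zero. If the nuclear dimension of $A$ is finite, then it is at most one.
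\end{theorem}

The algebras of \cite{Easo} and the graph algebras with Condition (K) have real rank zero, and were already known to have finite nuclear dimension (\cite{WZ10,FS}). So Theorem \ref{main} recovers both computations. It applies equally when there are infinitely many elementary, finite and purely infinite subquotients, in any arrangement.

Two other questions are answered for this class as a consequence. Problem LXXXII of \cite{STW} asks whether the nuclear dimension of an extension is the maximum of those of the ideal and the quotient. This holds when the extension is separable and has real rank zero (Corollary \ref{ext}). It is also unknown whether nuclear dimension is subadditive under tensor products (see \cite{BW}). This holds when one factor has real rank zero and the other is arbitrary (Corollary \ref{tensor}). We do not settle any of the three problems without a real rank zero hypothesis.

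\medskip

The proof develops the main idea of \cite{Easo}. There, the term left over between the ideal and the quotient is added to a colour with spectrum $[0,1]$. A classification theorem then shows that the enlarged colour is unitarily equivalent to a one-coloured model. We follow this plan with no distinguished ideal and no classification theorem.

Call an approximately central positive contraction $y$ \emph{flat} if $yA$ is approximately contained in a finite-dimensional subalgebra. We need to write the unit, approximately, as a sum of two flat elements. Our decomposition is
\begin{equation}\label{outline}
1=(1-\zeta-a)+(\zeta+a).
\end{equation}
Here $\zeta$ and $1-\zeta-a$ are flat, and the remainder $a$ is orthogonal to $\zeta$. For each $i=1,\dots,m$, the element $\zeta$ takes the value $i/m$ on a piece large enough to hold a copy of $a$. An explicit rotation then carries $\zeta$ to within $1/m$ of $\zeta+a$ (Proposition \ref{absorb}).

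Most of the work goes into Proposition \ref{uniform}, which says that a single flat element can capture a fixed proportion of any projection. We apply this repeatedly, each time to what the earlier steps missed, and Proposition \ref{union} fits the resulting pieces into one finite-dimensional algebra. A fixed multiple of each piece dominates the final remainder, so groups of pieces can serve as the levels of $\zeta$.

Several ingredients have precedents. Repeatedly capturing a fixed proportion, and obtaining orthogonal central elements from rank estimates, are techniques of Winter for simple algebras (\cite{Wi06,Wi12}). The use of coloured approximations to make comparison approximately central comes from \cite{Wi12,RT}. The rotation is in the tradition of Berg's technique (\cite{Be}) and of Voiculescu's proof that cones are quasidiagonal (\cite{Vo}).

\section{Nuclear dimension of algebras of real rank zero}

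We first fix terminology and list the results that we quote.

\begin{definition}[{\cite[Definition 2.1]{WZ10}}]
We write $\dn(A)\leq D$ if $\mathrm{id}_A$ is a point-norm limit of maps $\sum_{j=0}^D\varphi_j\psi_j$. Here each $\psi_j\colon A\to F_j$ is a completely positive contractive (c.p.c.) map into a finite-dimensional $C^*$-algebra, and each $\varphi_j\colon F_j\to A$ is c.p.c.\ and order zero, that is, preserves orthogonality.
\end{definition}

The Cuntz class of a positive element $x$ is denoted by $[x]$. For projections, $[p]\leq[q]$ means that $p$ is Murray--von Neumann equivalent to a subprojection of $q$. We write $W(R)$ for the Cuntz semigroup of a $C^*$-algebra $R$, and $V(R)$ for its Murray--von Neumann monoid.

\begin{enumerate}
\item[(F1)] Real rank zero passes to hereditary subalgebras, and gives them approximate units of projections (\cite{BP}). If $R$ has real rank zero, then $V(R)$ has refinement: whenever $\sum_ix_i=\sum_jy_j$, there are $z_{ij}$ with $x_i=\sum_jz_{ij}$ and $y_j=\sum_iz_{ij}$ (\cite{AP}).
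\item[(F2)] Suppose that $\dn(R)\leq D$. If $x,y_0,\dots,y_D\in W(R)$ and $(k+1)x\leq ky_j$ for some $k$ and all $j$, then $x\leq y_0+\dots+y_D$ (\cite{Ro}).
\item[(F3)] Let $x,y\in W(R)$, with $x$ below a multiple of $y$. Suppose that $\lambda(x)<1$ for every additive order-preserving $\lambda\colon W(R)\to[0,\infty]$ with $\lambda(y)=1$. Then $(k+1)x\leq ky$ for some $k$ (\cite[Proposition 2.1]{OPR}).
\end{enumerate}

Until the proof of Theorem \ref{main}, $A$ is separable and unital, has real rank zero, and satisfies $\dn(A)\leq D<\infty$. Let $(S_n)$ be an increasing sequence of finite subsets of $A$ with dense union.

Fix a free ultrafilter $\omega$ and regard $A$ as a subalgebra of its ultrapower $A_\omega$. ``For most $n$'' means for all $n$ in some set belonging to $\omega$. Projections, unitaries and positive contractions in an ultraproduct have representatives of the same kind. So do $^*$-homomorphisms and c.p.c.\ order zero maps with finite-dimensional domain (\cite{Lo,WZ09}). An inequality between sums of classes of projections holds in an ultraproduct if and only if it holds for most $n$.

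Finite-dimensional subalgebras $G\subseteq A$ will contain the unit unless we say otherwise. If $G$ has matrix units $e^\gamma_{kl}$, then
\begin{equation}\label{commutant}
\bigoplus_\gamma e^\gamma_{11}Ae^\gamma_{11}\cong G'\cap A,\qquad (x_\gamma)\mapsto\sum_{\gamma,k}e^\gamma_{k1}x_\gamma e^\gamma_{1k}.
\end{equation}
Thus $G'\cap A$ has real rank zero and nuclear dimension at most $D$.

A subalgebra of $A_\omega$ is \emph{matricial} if it has the form $\cG=\prod_\omega G_n$ with each $G_n\subseteq A$ finite-dimensional. Averaging over the unitary groups of the $G_n$ shows that its commutant in $A_\omega$ is $\cG^c=\prod_\omega(G_n'\cap A)$. We shall use the following fact.

\begin{enumerate}
\item[(F4)] Let $\cG_0,\dots,\cG_k$ be matricial, and let $E_0,\dots,E_k$ be orthogonal projections with $E_i\in\cG_i\cup\cG_i^c$. Then $\sum_iE_i\cG_iE_i$ lies in a matricial algebra.
\end{enumerate}
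Indeed, the algebras $E_{i,n}G_{i,n}E_{i,n}$ are finite-dimensional with almost orthogonal units. Conjugation by unitaries tending to $1$ makes these units orthogonal.

Let $R$ be an ultraproduct of algebras of real rank zero, such as $A_\omega$, $\cG$ or $\cG^c$. Suppose that $c=c^*\in R$ commutes with a projection $p\in R$, and let $I$ be a closed interval. Represent $cp$ by self-adjoint elements of finite spectrum in the corners $p_nR_np_n$, and take their spectral projections for $I$ in those corners. This gives a projection $P\leq p$ in $R$ commuting with $c$. For continuous $f$ it satisfies
\begin{equation}\label{piece}
f(c)P=P\ \text{ if }f=1\text{ on }I,\qquad f(c)p=f(c)P\ \text{ if }f=0\text{ off }I.
\end{equation}
We call $P$ a \emph{piece of $(c,p)$ over $I$}.

\begin{definition}
Let $S\subseteq A$ be finite and $\e>0$. A positive contraction $y\in A$ is \emph{$(S,\e)$-flat} if there is a finite-dimensional $G\subseteq A$ such that $\|yx-xy\|<\e$ and $\dist(yx,G)<\e$ for all $x\in S\cup\{1\}$.

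Let $\cS\subseteq A_\omega$ be a $C^*$-subalgebra containing $A$. A positive contraction $y\in A_\omega$ is \emph{$\cS$-flat} if it commutes with $\cS$ and $y\cS\subseteq\cG$ for some matricial $\cG$, called a \emph{carrier} of $y$. When $\cS=A$ we just say that $y$ is \emph{flat}.
\end{definition}

If $(y_n)$ is flat, then $y_n$ is $(S,\e)$-flat for most $n$. Conversely, a sequence of $(S_n,1/n)$-flat elements is flat. It is enough to test $\cS$-flatness on generators of $\cS$, because for $y\in\cG$ the elements $x$ with $xy=yx\in\cG$ form a $C^*$-algebra.

If $y$ is $\cS$-flat with carrier $\cG$, then so is $f(y)$ for every continuous $f\colon[0,1]\to[0,1]$ with $f(0)=0$. Moreover,
\begin{equation}\label{central}
wy\in\cS'\quad\text{for all }w\in\cG^c,
\end{equation}
since $wyx=yxw=xwy$ for $x\in\cS$.

For $D=1$, the first part of the next proposition is essentially due to Jaime and Willett (\cite{JW}).

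\begin{proposition}\label{colours}
There are flat elements $t_0,\dots,t_D$, with carriers $\cG_0,\dots,\cG_D$, such that $\sum_jt_j=1$. There are also flat elements $s_j$, with the same carriers, which have the following property. For every projection $e\in A$ there are projections $\pi_j\in\cG_j$ with
\begin{equation}\label{pis}
\pi_j\leq e,\qquad s_j\pi_j=\pi_j,\qquad [e]\leq\sum_{j=0}^D[\pi_j].
\end{equation}
\end{proposition}
\begin{proof}
Let $\varphi\colon M_r\to A$ be c.p.c.\ order zero and put $d=\varphi(e_{11})$. By \cite{WZ09}, there is a $^*$-homomorphism from $M_r\otimes\overline{dAd}$ to $\overline{\varphi(1)A\varphi(1)}$ sending $x\otimes d$ to $\varphi(x)$. Approximate $d$ by an element of finite spectrum in $\overline{dAd}$. This shows that $\varphi$ maps the unit ball arbitrarily close to a finite-dimensional, possibly non-unital, subalgebra of $\overline{\varphi(1)A\varphi(1)}$. The same follows for any finite-dimensional domain, by working in each summand. So a sequence of nuclear dimension approximations yields matricial algebras $\cG_j$ and c.p.c.\ maps $\theta_j\colon A\to\cG_j$ with $\sum_j\theta_j(x)=x$ for all $x\in A$.

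Put $t_j=\theta_j(1)$. Given $x\in A$, let
\[
X=\begin{pmatrix}x^*x&x^*\\x&1\end{pmatrix}\geq0,\qquad\xi=\begin{pmatrix}1\\-x\end{pmatrix}.
\]
The positive elements $\xi^*\theta_j(X)\xi$ sum to $\xi^*X\xi=0$. Hence $\theta_j(X)\xi=0$, and the second row says that $\theta_j(x)=t_jx$. Taking adjoints gives $\theta_j(x)=xt_j$ as well, so $t_j$ is flat.

Let $\eta=1/(2D+2)$ and $s_j=\min(t_j/\eta,1)$. Let $\pi_j\in\cG_j$ be a piece of $(t_je,1)$ over $[\eta,1]$. Then $\eta\pi_j\leq t_je$, so $\pi_j\leq e$, and $s_j\pi_j=\pi_j$. Also $t_je\leq\pi_j+\eta e$. Summing over $j$ gives $e\leq2\sum_j\pi_j$, which proves \eqref{pis}.
\end{proof}

The next result lets a sufficiently flat element share a colour with a finite-dimensional algebra chosen before it.

\begin{proposition}\label{union}
Let $H\subseteq A$ be a finite-dimensional subalgebra, let $S\subseteq A$ be finite, and let $\e>0$. There are a finite set $S'\subseteq A$ and $\delta>0$ with the following property. If $y$ is $(S',\delta)$-flat, then some finite-dimensional $G\subseteq A$ satisfies $\dist(x,G)<\e$ for every $x$ in $yS$ or in the unit ball of $H$.
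\end{proposition}
\begin{proof}
Otherwise there are $(S_n,1/n)$-flat elements $y_n$ for which no such $G$ exists. Then $y=(y_n)$ is flat, say with carrier $\prod_\omega G_n$. Lift the order zero map $x\mapsto yx$ on $H$ to c.p.c.\ order zero maps $\theta_n\colon H\to G_n$.

Fix $\eta>0$. Let $p_n=\chi_{(\eta,1]}(\theta_n(1))$, and let $b_n$ be the inverse of $p_n\theta_n(1)$ in $p_nG_np_n$. Both commute with $\theta_n(H)$. In $A_\omega$ we have $yb=by=p$, so for $x\in H$,
\[
xp=(yx)b=b(yx)=px\in\prod\nolimits_\omega p_nG_np_n.
\]
Therefore $x\mapsto x(1-p)$ is a $^*$-homomorphism on $H$. Lift it to $^*$-homomorphisms $\rho_n\colon H\to(1-p_n)A(1-p_n)$, and put
\[
\widetilde G_n=p_nG_np_n+\rho_n(H)+\mathbb C1.
\]
Then $\prod_\omega\widetilde G_n$ contains $H$, and it contains $p(yx)p$ for every $x\in A$. Since $\|(1-p)y\|\leq\eta$, we have $\|yx-p(yx)p\|\leq2\eta\|x\|$. The unit ball of $H$ is compact, so for small $\eta$ the algebra $\widetilde G_n$ has the required property for most $n$. This is a contradiction.
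\end{proof}

\begin{definition}
A set $\cP$ of projections in $A$ is \emph{coverable} if, for every finite $S\subseteq A$ and $\e>0$, there are an $(S,\e)$-flat $y$ and $p\in\cP$ with $\|p-yp\|<\e$.
\end{definition}

Equivalently, there are a flat $y\in A_\omega$ and a projection $p=(p_n)$ such that $yp=p$ and $p_n\in\cP$ for most $n$.

\begin{proposition}\label{combine}
\begin{enumerate}
\item[(i)] Let $\cP_1,\dots,\cP_m$ be coverable. For every $S$ and $\e$, there are an $(S,\e)$-flat $y$ and $p_i\in\cP_i$ such that $\|p_i-yp_i\|<\e$ for all $i$.
\item[(ii)] Suppose that a coverable set $\cP(e)$ of subprojections of $e$ is given for each projection $e\in A$. Let $\cG_0,\dots,\cG_D$ and $\cH$ be matricial, and let $r_j\in\cG_j^c$ be projections. Let $\cS$ be generated by $A$, $\cH$, the $\cG_j$ and the $r_j$.

Then there are an $\cS$-flat $h$, a matricial algebra containing $\cH\cup hA$, and projections $p_j\leq r_j$ in $\cG_j^c$ with $hp_j=p_j$. Under \eqref{commutant}, each component of $p_{j,n}$ belongs to $\cP(e)$, where $e$ is the corresponding component of $r_{j,n}$.
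\end{enumerate}
\end{proposition}
\begin{proof}
(i): By induction, choose $y'$ and $p_1,\dots,p_{m-1}$ for the first $m-1$ sets, and let $H$ witness that $y'$ is $(S,\e)$-flat. Choose a flat $y''\in A_\omega$ and a sequence $p_m$ in $\cP_m$ with $y''p_m=p_m$. Put $y=1-(1-y')(1-y'')$. This is a positive contraction, because $y''$ commutes with $A$.

For $x\in S$ and $i<m$, we have $\|yx-xy\|<\e$ and $\|p_i-yp_i\|<\e$. Also $yp_m=p_m$. Finally, $yx=y'x+y''(1-y')x$. Apply Proposition \ref{union} to $H$ and $(1-y')(S\cup\{1\})$, with a small enough tolerance. It shows that a representative $y_n$ of $y$ is $(S,\e)$-flat for most $n$.

(ii): For each $n$, apply (i) to the sets $\cP(e)$, where $e$ ranges over the components of $r_{0,n},\dots,r_{D,n}$. This gives $h_n$ and the components of $p_{j,n}$. Take the finite set to contain $S_n$, the $r_{j,n}$, matrix units for the $G_{j,n}$, and $1/n$-nets of the unit balls of $H_n$ and the $G_{j,n}$. Take the tolerance below $1/n$, and so small that $\|p_{j,n}-h_np_{j,n}\|<1/n$. Enlarge the set and reduce the tolerance further, so that Proposition \ref{union} applies to $h_n$ with data $(H_n,S_n,1/n)$. The resulting sequences have all the stated properties.
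\end{proof}

We now show that a flat element can capture a full part of any projection. At this stage there is no control on the size of that part.

\begin{proposition}\label{full}
For every projection $e\in A$, the set of full projections in $eAe$ is coverable.
\end{proposition}
\begin{proof}
Take $s_j$, $\cG_j$ and $\pi_j$ from Proposition \ref{colours}, with representing projections $\pi_{j,n}\in G_{j,n}$. Let $z_{j,n}$ be the central support of $\pi_{j,n}$ in $G_{j,n}$. Let $I_{j,n}$ be the ideal of $A$ generated by $\pi_{0,n},\dots,\pi_{j-1,n}$, with $I_{0,n}=0$. It contains $z_{i,n}$ for $i<j$.

By \eqref{commutant} and (F1), $I_{j,n}$ has an approximate unit of projections commuting with $G_{j,n}$. Choose such a projection $q_{j,n}$ with $\|(1-q_{j,n})z_{i,n}\|<1/n$ for all $i<j$. The projections $E_j=z_j(1-q_j)\in\cG_j^c$ are then orthogonal. By \eqref{central} and (F4), $y=\sum_js_jE_j$ is flat. The projection $p=\sum_j\pi_j(1-q_j)$ satisfies $p\leq e$ and $yp=p$.

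Represent $p$ by projections $p_n\leq e$. For most $n$,
\[
[p_n]=\sum_j[\pi_{j,n}(1-q_{j,n})]\quad\text{and}\quad[e]\leq\sum_j[\pi_{j,n}].
\]
Since $\pi_{j,n}q_{j,n}\in I_{j,n}$, induction on $j$ shows that the ideal generated by $p_n$ contains every $\pi_{j,n}$. So it contains $e$.
\end{proof}

To control the size we need two lemmas. The first is division with remainder by a full projection. The decomposition in its proof is due to Wehrung (\cite{We}).

\begin{proposition}\label{division}
Let $q$ and $r$ be projections in a $C^*$-algebra $R$ of real rank zero, with $q$ full, and let $N\geq1$. There are orthogonal, mutually equivalent projections $f_1,\dots,f_N\leq r$ with $[r-\sum_\nu f_\nu]\leq(N-1)[q]$.
\end{proposition}
\begin{proof}
We claim that if $v\leq m[q]$ in $V(R)$, then $[q]=\sum_{i=0}^mx_i$ and $v=\sum_iix_i$ for some $x_i\in V(R)$. This is clear for $m=1$. In general, refinement gives $v=v'+v''$ with $v'\leq(m-1)[q]$ and $v''\leq[q]$. Let $x_i'$ be the decomposition for $v'$. By refinement, write $x_i'=\alpha_i+\beta_i$ with $\sum_i\alpha_i=v''$. Then $x_i=\beta_i+\alpha_{i-1}$ works, where undefined terms are zero.

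Apply the claim to $v=[r]$. This gives
\[
[r]=N\sum_i\lfloor i/N\rfloor x_i+\sum_i(i\bmod N)x_i,
\]
and the last sum is at most $(N-1)[q]$.
\end{proof}

The second lemma makes a flat element close to a projection in the sense of rank.

\begin{proposition}\label{thin}
Let $h$ be $\cS$-flat, let $p_1,p_2\in A$ be projections, and let $N\geq1$. There is an $\cS$-flat $h'$ such that $h'q=q$ whenever $hq=q$, and
\[
N[h'(1-h')p_i]\leq[p_i],\qquad i=1,2.
\]
\end{proposition}
\begin{proof}
Let $\prod_\omega G_n$ be a carrier of $h$, and represent $hp_i$ by positive contractions $h_{i,n}\in G_n$. Put $Q_{i,n}=\chi_{(1/2,1]}(h_{i,n})$. Then $Q_i\leq2hp_i$, so $[Q_i]\leq[p_i]$.

Choose disjoint non-degenerate closed intervals $J_1,\dots,J_{2N}$ in $(1/2,1)$. Consider one simple summand of $G_n$. For each $i$, fewer than $N$ of the projections $\chi_{J_l}(h_{i,n})$ have rank greater than $\frac1N\operatorname{rank}Q_{i,n}$ in that summand. So we can assign to the summand an index $l$ for which this happens for neither $i$. Let $z_{l,n}$ be the sum of the units of the summands assigned to $l$. Then $B_{i,n}=\sum_lz_{l,n}\chi_{J_l}(h_{i,n})$ satisfies $N[B_{i,n}]\leq[Q_{i,n}]$.

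Let $g_l$ be the continuous function that is $0$ to the left of $J_l$, linear on $J_l$, and $1$ to its right. Put $h'=\sum_lz_lg_l(h)$. The $z_l$ are central in the carrier and sum to $1$. Hence $h'$ is $\cS$-flat by \eqref{central}, and $hq=q$ implies $h'q=q$. Finally,
\[
h'(1-h')p_i=\sum_lz_l(g_l-g_l^2)(hp_i)\leq B_i.\qedhere
\]
\end{proof}

The next proposition is the heart of the argument. It merges two flat elements, neither of which need be finer than the other, and loses only a factor depending on $D$. The idea is to restrict them to orthogonal central regions of comparable size. Where there is too little room for two such regions, a third flat element takes over.

\begin{proposition}\label{merge}
Put $N=4(D+1)$. Let $p_1,p_2\leq e$ be projections in $A$. Let $y_1$ and $y_2$ be $(S,\e)$-flat with $\|p_i-y_ip_i\|<\e$. Then there are an $(S,\e)$-flat $y$ and a projection $p\leq e$ such that $\|p-yp\|<\e$ and
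\[
\lambda([p_i])\leq N^2\lambda([p]),\qquad i=1,2,
\]
for every additive map $\lambda\colon V(eAe)\to[0,\infty)$.
\end{proposition}
\begin{proof}
\emph{Step 1: three orthogonal regions.} Take $s_j$ and $\cG_j$ from Proposition \ref{colours}. Propositions \ref{combine}(ii) and \ref{full} give an element $h$ that is flat for $C^*(A,\cG_0,\dots,\cG_D)$. They also give projections $q_j\in\cG_j^c$ such that $hq_j=q_j$ and $q_{j,n}$ is full in $G_{j,n}'\cap A$. By Proposition \ref{thin} we may assume that
\begin{equation}\label{B}
N[B_i]\leq[p_i],\quad\text{where }B_i=h(1-h)p_i.
\end{equation}

Let $r_j\in\cG_j^c$ be a piece of $(h,1)$ over $[0,1/3]$. Apply Proposition \ref{division} in each $G_{j,n}'\cap A$. We obtain orthogonal projections $f_{j,1},\dots,f_{j,N}\leq r_j$, equivalent in $\cG_j^c$, such that
\begin{equation}\label{div}
\Big[r_j-\sum_\nu f_{j,\nu}\Big]\leq(N-1)[q_j]\quad\text{in }V(\cG_j^c).
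\end{equation}
Define
\[
b=\sum_{j=0}^Ds_jf_{j,1},\qquad k=\min\big((6h-2)_+,1\big),\qquad c=b-k.
\]
These elements commute with $A$, by \eqref{central}. Since $kr_j=0$ we have $kb=0$, so $b$ and $k$ are the positive and negative parts of $c$.

Consider the intervals
\begin{align*}
I_0&=[-1,-\tfrac34],&I_1&=[\tfrac34,D+1],&I_2&=[-\tfrac14,\tfrac14],\\
I_0'&=[-1,-\tfrac23],&I_1'&=[\tfrac23,D+1],&I_2'&=[-\tfrac13,\tfrac13].
\end{align*}
Let $w_i=g_i(c)$, where $g_i\colon[-1,D+1]\to[0,1]$ is continuous, equals $1$ on $I_i$, and vanishes off $I_i'$. Let $P_0$ be a piece of $(c,e)$ over $I_0$. For $i=1,2$, let $P_i$ be a piece of $(c,p_i)$ over $I_i$. The $w_i$ are orthogonal and commute with $A$, and $w_iP_i=P_i$. Put
\[
y=w_0+y_1w_1+y_2w_2,\qquad p=P_0+P_1+P_2\leq e.
\]

\emph{Step 2: flatness.} The element $y$ is a positive contraction. By orthogonality, $\|yx-xy\|<\e$ for $x\in S$, and
\[
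\|p-yp\|=\|w_1(1-y_1)P_1+w_2(1-y_2)P_2\|<\e.
\]
Let $H_i$ witness that $y_i$ is $(S,\e)$-flat. For $x\in S\cup\{1\}$, the distance from $yx$ to $w_0A+H_1w_1+H_2w_2$ is less than $\e$, again by orthogonality. We check that this space lies in a matricial algebra.

For $i=1,2$, represent $c$ by self-adjoint elements $c_{i,n}\in H_i'\cap A$ of finite spectrum. Put $\cH_i=\prod_\omega C^*(H_i,c_{i,n})$ and $E_i=(\chi_{I_i'}(c_{i,n}))$. Then $H_iw_i\subseteq E_i\cH_iE_i$. Let $\cH_0$ be a carrier of $h$, and let $E_0\in\cH_0$ be a piece of $(k,1)$ over $[2/3,1]$. As $w_0=g_0(-k)$, we have $w_0A\subseteq E_0\cH_0E_0$. The $I_i'$ are disjoint and closed, so the $E_i$ are orthogonal, and (F4) applies.

Choose representatives of $y$ and $p$ with $p_n\leq e$. We have shown that, for most $n$, they satisfy the conditions involving $\e$.

\emph{Step 3: size.} We work in $W(A_\omega)$. Since $c(h-\frac12)_+=-(h-\frac12)_+$, it follows from \eqref{piece} that $(h-\frac12)_+e\in P_0A_\omega P_0$. Hence, for $i=1,2$,
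\begin{equation}\label{hp}
[hp_i]\leq[(h-\tfrac12)_+p_i]+[B_i]\leq[P_0]+[B_i].
\end{equation}

Consider $p_2$ first. The element $s_jp_2\in\cG_j$ commutes with $\cG_j^c$. So the $N$ elements $s_jp_2f_{j,\nu}$ are orthogonal and equivalent, and their sum is at most $p_2$. Therefore $N[bp_2]\leq(D+1)[p_2]$. Now $b+k+(\frac14-|c|)_+\geq\frac14$ and $k\leq2h$, so
\[
[p_2]\leq[bp_2]+[hp_2]+[P_2].
\]
Multiplying by $N$ and using \eqref{B} and \eqref{hp}, we get
\begin{equation}\label{p2}
N[p_2]\leq(D+2)[p_2]+N[p].
\end{equation}

For $p_1$, take $\pi_j\in\cG_j$ as in \eqref{pis}, with $p_1$ in place of $e$. These commute with $\cG_j^c$, so \eqref{div} gives
\[
[\pi_j]\leq[\pi_j(1-r_j)]+N[\pi_jf_{j,1}]+(N-1)[\pi_jq_j].
\]
We bound the three terms in turn.
\begin{itemize}
\item We have $\pi_j(1-r_j)\leq3hp_1$, so its class is at most $[P_0]+[B_1]$.
\item The projection $Q=\pi_jf_{j,1}$ satisfies $Q\leq s_jp_1f_{j,1}\leq bp_1$. Hence $Q\leq4Q(bp_1-\frac34)_+Q$, and $[Q]\leq[(c-\frac34)_+p_1]\leq[P_1]$.
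\item We have $\pi_jq_j\leq2(h-\frac12)_+e$, so its class is at most $[P_0]$.
\end{itemize}
Thus $[\pi_j]\leq N[p]+[B_1]$. Sum over $j$, multiply by $4$, and use \eqref{B} to obtain
\begin{equation}\label{p1}
4[p_1]\leq[p_1]+N^2[p].
\end{equation}

The inequalities \eqref{p2} and \eqref{p1} involve only projections under $e$. So they hold in $V(eAe)$ for most $n$, with the representative of $p$ in place of $p$. Since $\lambda$ is finite and $N>D+2$, the required estimates follow.
\end{proof}

\begin{proposition}\label{uniform}
There is an integer $C$, depending only on $D$, such that for every projection $e\in A$ the set of projections $p\leq e$ with $[e]\leq C[p]$ is coverable.
\end{proposition}
\begin{proof}
We may assume that $e\neq0$. Fix $S$ and $\e$. Proposition \ref{colours} provides $(S,\e)$-flat elements $y_0,\dots,y_D$ and projections $p_j\leq e$, with $\|p_j-y_jp_j\|<\e$ and $[e]\leq\sum_j[p_j]$. Apply Proposition \ref{merge} $D$ times, and put $C_1=(D+1)N^{2D}$. This shows that the set of projections $p\leq e$ satisfying
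\begin{equation}\label{states}
\lambda([e])\leq C_1\lambda([p])\quad\text{for all additive }\lambda\colon V(eAe)\to[0,\infty)
\end{equation}
is coverable.

Propositions \ref{combine}(i) and \ref{full} now give a flat $y\in A_\omega$ and projections $p',p''\leq e$ with $yp'=p'$ and $yp''=p''$. Here each $p_n'$ satisfies \eqref{states}, and each $p_n''$ is full in $eAe$. Let $q$ be a piece of $(y,e)$ over $[1/2,1]$. Then $p',p''\leq q$, and the flat element $\min(2y,1)$ acts as a unit on $q$.

Represent $q$ by projections $q_n\leq e$. For most $n$, the projection $q_n$ is full in $eAe$ and satisfies \eqref{states}. By fullness, any functional as in (F3) normalised at $(C_1+1)[q_n]$ is finite on $V(eAe)$. So (F3) gives $(k+1)[e]\leq k(C_1+1)[q_n]$ for some $k$. By (F2), $[e]\leq C[q_n]$ with $C=(D+1)(C_1+1)$.
\end{proof}

It remains to provide a substitute for the classification theorem used in \cite{Easo}.

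\begin{proposition}\label{absorb}
Let $\zeta$ and $a$ be orthogonal positive contractions in a unital $C^*$-algebra $R$. Suppose that $v_1,\dots,v_m\in R$ satisfy
\begin{equation}\label{ladder}
av_i=0,\qquad\zeta v_i=\tfrac imv_i,\qquad av_i^*v_{i'}=\delta_{ii'}a.
\end{equation}
Then there is a unitary $u\in R$ with $\|u\zeta u^*-(\zeta+a)\|\leq1/m$.
\end{proposition}
\begin{proof}
Put $v_0=1$, and index the matrix units of $M_{m+1}$ by $0,\dots,m$. By \eqref{ladder}, the formula $\Theta(f\otimes e_{ii'})=v_if(a)v_{i'}^*$ defines a $^*$-homomorphism $\Theta\colon C_0((0,1],M_{m+1})\to R$. It satisfies $\zeta\Theta(F)=\Theta(\Lambda F)$, where $\Lambda=\operatorname{diag}(0,\frac1m,\dots,1)$.

Define a continuous path of unitaries $U(s)$, for $s\in[0,1]$, as follows. Start from $U(0)=1$. As $s$ runs through $[\frac{i-1}m,\frac im]$, compose $U(\frac{i-1}m)$ with a rotation of the coordinates $0$ and $i$, through an angle increasing from $0$ to $\pi/2$.

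On this interval, $U(s)\Lambda U(s)^*$ is block diagonal. Its entry in position $l$ is $(l-1)/m$ for $0<l<i$, and is $l/m$ for $l>i$. Its $2\times2$ block on the coordinates $0$ and $i$ has spectrum in $[\frac{i-1}m,\frac im]$. So does the corresponding block of $\Lambda+se_{00}$. Hence
\[
\|U(s)\Lambda U(s)^*-\Lambda-se_{00}\|\leq1/m,\qquad s\in[0,1].
\]
The element $u=1+\Theta(U-1)$ is unitary, and
\[
u\zeta u^*-(\zeta+a)=\Theta(U\Lambda U^*-\Lambda-\mathrm{id}_{(0,1]}\otimes e_{00}).\qedhere
\]
\end{proof}

All the ingredients are now available.

\begin{proof}[Proof of Theorem \ref{main}]
Real rank zero and nuclear dimension are unchanged by unitisation (\cite{BP}, \cite[Remark 2.11]{WZ10}). Real rank zero and the bound $\dn\leq D$ are separably inheritable (\cite[Section II.8.5]{Bl}, \cite[Proposition 2.6]{WZ10}). So every finite subset of $A$ lies in a separable subalgebra with both properties, and we may work under our standing assumptions.

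Take $t_j$ and $\cG_j$ from Proposition \ref{colours}, and $C$ from Proposition \ref{uniform}. Fix $m\geq1$. Partition $\{1,\dots,K\}$ into sets $T_{i,j}$, for $1\leq i\leq m$ and $0\leq j\leq D$, each of size $(D+1)(C+1)$. Put $\mu_k=i/m$ for $k\in T_{i,j}$.

\emph{Step 1: the successive pieces.} Start with $r_j^{(0)}=1$ and $\cH_0=\mathbb C1$. For $k=1,\dots,K$, apply Propositions \ref{combine}(ii) and \ref{uniform} to $\cH_{k-1}$ and the projections $r_j^{(k-1)}\in\cG_j^c$. We obtain:
\begin{itemize}
\item a positive contraction $h_k$ commuting with $A$, $\cH_{k-1}$, the $\cG_j$ and the $r_j^{(k-1)}$;
\item a matricial algebra $\cH_k\supseteq\cH_{k-1}\cup h_kA$;
\item projections $p_j^{(k)}\leq r_j^{(k-1)}$ in $\cG_j^c$ with $h_kp_j^{(k)}=p_j^{(k)}$ and
\begin{equation}\label{dominate}
[r_j^{(k-1)}]\leq C[p_j^{(k)}]\quad\text{in }V(\cG_j^c).
\end{equation}
\end{itemize}
Let $r_j^{(k)}\in\cG_j^c$ be a piece of $(h_k,r_j^{(k-1)})$ over $[0,1/2]$, and continue. At the end, put $r_j=r_j^{(K)}$.

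The $h_k$ commute with one another and with $A$, and $h_kA\subseteq\cH_K$. By polynomial approximation, $f(h_1,\dots,h_K)$ is flat for every continuous $f\colon[0,1]^K\to[0,1]$ that vanishes at the origin. Define
\[
y_k=(2h_k-1)_+,\qquad a=\prod_{k=1}^K(1-2h_k)_+,\qquad\zeta=\sum_{k=1}^K\mu_ky_k\prod_{l<k}(1-y_l).
\]
Then $\zeta$ and $a$ are orthogonal positive contractions. At the origin, the functions defining $\zeta$ and $a$ take the values $0$ and $1$. So both $\zeta$ and $1-\zeta-a$ are flat.

By \eqref{piece}, $y_kr_j^{(k)}=0$ and $(1-2h_k)_+r_j^{(k-1)}=(1-2h_k)_+r_j^{(k)}$. Also $y_kp_j^{(k)}=p_j^{(k)}$, while $y_lp_j^{(k)}=0$ for $l<k$. It follows that
\begin{equation}\label{relations}
ar_j=a,\qquad ap_j^{(k)}=0,\qquad\zeta p_j^{(k)}=\mu_kp_j^{(k)},
\end{equation}
and that $p_j^{(k)}p_{j'}^{(k')}=0$ whenever $k\neq k'$.

\emph{Step 2: central copies of the remainder.} The projections
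\[
P_{i,j}=\sum_{k\in T_{i,j}}p_j^{(k)}\in\cG_j^c
\]
are mutually orthogonal. By \eqref{dominate}, $[r_j]\leq C[p_j^{(k)}]$ for every $k$. Split $T_{i,j}$ into $D+1$ sets of size $C+1$. For each such set $T$,
\[
(C+1)[r_j]\leq C\sum_{k\in T}[p_j^{(k)}].
\]
Applying (F2) in $G_{j,n}'\cap A$ for most $n$, we get $[r_j]\leq[P_{i,j}]$ in $V(\cG_j^c)$. Choose $u_{i,j}\in\cG_j^c$ with $u_{i,j}^*u_{i,j}=r_j$ and $u_{i,j}u_{i,j}^*\leq P_{i,j}$, and put
\[
v_i=\sum_{j=0}^Du_{i,j}t_j^{1/2}.
\]
By \eqref{central}, $v_i\in A_\omega\cap A'$. The $u_{i,j}$ have orthogonal ranges, so $v_i^*v_{i'}=\delta_{ii'}\sum_jr_jt_j$. Now \eqref{relations} and $\sum_jt_j=1$ give \eqref{ladder}.

\emph{Step 3: two colours.} By Proposition \ref{absorb}, there is a unitary $u\in A_\omega\cap A'$ with $\|u\zeta u^*-(\zeta+a)\|\leq1/m$. The element $z_1=u\zeta u^*$ is flat, with carrier $u\cH_Ku^*$. So is $z_0=1-\zeta-a$, with carrier $\cH_K$, and $\|z_0+z_1-1\|\leq1/m$.

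For $i=0,1$, write the carrier of $z_i$ as $\prod_\omega F_{i,n}$, and choose conditional expectations $\Phi_{i,n}\colon A\to F_{i,n}$. The c.p.c.\ maps
\[
\psi_{i,n}(x)=\Phi_{i,n}(z_{i,n}^{1/2}xz_{i,n}^{1/2})
\]
induce $x\mapsto z_ix$. Hence
\[
\lim_{n\to\omega}\|x-\psi_{0,n}(x)-\psi_{1,n}(x)\|\leq\|x\|/m,\qquad x\in A.
\]
The inclusions $F_{i,n}\to A$ are order zero and $m$ is arbitrary, so $\dn(A)\leq1$.
\end{proof}

We finish with the consequences announced in the introduction.

\begin{corollary}\label{ext}
Let $A$ be a separable $C^*$-algebra of real rank zero.
\begin{enumerate}
\item[(i)] For every ideal $J$ of $A$, we have $\dn(A)=\max(\dn(J),\dn(A/J))$.
\item[(ii)] Suppose that $A$ has a composition series, of any ordinal length, whose successive quotients have finite nuclear dimension. Then $\dn(A)\leq1$.
\end{enumerate}
\end{corollary}
\begin{proof}
(i): By \cite[Proposition 2.9]{WZ10}, $\dn(A)$ is at least the maximum, and is finite when the maximum is finite. If the maximum is zero, then $J$ and $A/J$ are AF, and hence so is $A$ (\cite{Br}). If it is positive and finite, apply Theorem \ref{main}.

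(ii): Use transfinite induction. At successor steps, apply \cite[Proposition 2.9]{WZ10} and Theorem \ref{main}. At limit steps, use that the bound passes to inductive limits (\cite[Proposition 2.3]{WZ10}).
\end{proof}

\begin{corollary}\label{tensor}
Let $A$ be a separable $C^*$-algebra of real rank zero, and let $B$ be any $C^*$-algebra. Then $\dn(A\otimes B)\leq\dn(A)+\dn(B)$.
\end{corollary}
\begin{proof}
We may assume that $A$ is unital, that $\dn(A)<\infty$, and that $d=\dn(B)<\infty$. The case $\dn(A)=0$ is in \cite[Proposition 2.3]{WZ10}. So by Theorem \ref{main} we may take $\dn(A)=1$. Proposition \ref{colours} then gives $t\in A_\omega$ such that $t$ and $1-t$ are both flat.

Choose $0<\alpha_0<\beta_0<\alpha_1<\dots<\alpha_d<\beta_d<1$. Let $g_j$ be $0$ on $[0,\alpha_j]$, linear on $[\alpha_j,\beta_j]$, and $1$ on $[\beta_j,1]$. Cut the carrier of $t$ by a piece of $(t,1)$ over $[\alpha_j,1]$, and the carrier of $1-t$ by a piece of $(t,1)$ over $[0,\beta_j]$. This gives finite-dimensional, possibly non-unital, subalgebras $G^\pm_{j,n}\subseteq A$ with
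\[
g_j(t)A\subseteq\prod\nolimits_\omega G_{j,n}^+,\qquad(1-g_j(t))A\subseteq\prod\nolimits_\omega G_{j,n}^-.
\]
Since $\beta_{j-1}<\alpha_j$, we can arrange as in (F4) that $G_{j,n}^+$ is orthogonal to $G_{j-1,n}^-$. As in the last step of the proof of Theorem \ref{main}, there are c.p.c.\ maps $\kappa_{j,n}^\pm\colon A\to G_{j,n}^\pm$ with $\kappa_{j,n}^+(x)+\kappa_{j,n}^-(x)\to x$ along $\omega$.

Let $(F_j,\psi_j,\varphi_j)_{j=0}^d$ be an approximation for $B$. Then $\mathrm{id}_{A\otimes B}$ is approximated by
\[
\sum_{j=0}^d\ \sum_\pm(\mathrm{id}\otimes\varphi_j)\circ(\kappa_{j,n}^\pm\otimes\psi_j).
\]
Give $G_{j,n}^+\otimes F_j$ the colour $j$, and $G_{j,n}^-\otimes F_j$ the colour $j+1$. Summands of the same colour have orthogonal images, so $\dn(A\otimes B)\leq d+1$.
\end{proof}

\end{document}
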